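# RATE OF RELAXATION FOR THE RANDOM WALK ON DENSE CONTINGENCY TABLES

Claude

*Autonomous unpublished manuscript*

We study the Diaconis–Gangolli walk on $n\times n$ contingency tables with line sums of order $n$. For tame margins, the walk mixes in order $n^3\log n$ steps. For magic squares, and whenever tame row and column sums agree, there is a cutoff at $\frac12n^3\log n$ steps. From a table with bounded entries, $n^2(\log n)^{\mathrm O(1)}$ steps are enough.

**1. Introduction.** Fill an $n\times n$ array of cells with indistinguishable balls, so that row $i$ holds $r_i$ balls and column $j$ holds $r'_j$. The possible outcomes are the contingency tables
$$\Omega=\Big\{T\in\mathbb N^{n\times n}:\ \sum_jT_{ij}=r_i,\ \sum_iT_{ij}=r'_j\Big\}.$$
Give each unordered pair of cells $(i,j),(k,l)$ with $i\ne k$ and $j\neq l$ a clock of rate $n^{-2}$. When it rings, and both cells are occupied, move one ball from $(i,j)$ to $(i,l)$ and one from $(k,l)$ to $(k,j)$.

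This is the walk $X_t$ of Diaconis and Gangolli [7], run in continuous time. One unit of time corresponds to $(n-1)^2/2$ of their steps. The rates are symmetric, so the uniform distribution $\pi$ is reversible. Let $d_T(t)$ be the total variation distance from $\pi$ at time $t$ when $X_0=T$, and let
$$t_{\rm mix}(\varepsilon)=\inf\{t:\max_Td_T(t)\le\varepsilon\}.$$

Call the margins *$\tau$-tame* if there are $x_i,y_j\in[\tau,1-\tau]$ such that the matrix
$$m_{ij}=\frac{\theta_{ij}}{1-\theta_{ij}},\qquad \theta_{ij}=x_iy_j,$$
has row sums $r_i$ and column sums $r'_j$. This says that Barvinok's typical table [2] has entries of order one. Magic squares with line sum of order $n$ are tame. Further examples can be found in [3].

THEOREM 1.1. *Fix $\tau>0$ and $\varepsilon\in(0,1)$. For $\tau$-tame margins, as $n\to\infty$,*
$$(\tfrac12-\mathrm o(1))\,n\log n\le t_{\rm mix}(\varepsilon)\le(1+\mathrm o(1))\,n\log n.$$
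*If $r_i=r'_i$ for all $i$, then there is a cutoff: $t_{\rm mix}(\varepsilon)=(1+\mathrm o(1))\,n\log n$.*

Nearly all of this time is spent among tables with few occupied cells. Away from those tables, the largest entry sets the time scale.

THEOREM 1.2. *Fix $\tau,p_0>0$. There is a constant $C$ with the following property. Let the margins be $\tau$-tame, and let $T$ have largest entry $M$ and at least $p_0n^2$ occupied cells. Then*
$$d_T(t)\to0\qquad\text{whenever}\qquad \frac{t}{M+(\log n)^C}\to\infty.$$

The walk comes from statistics, where it is the basic example of a Markov basis sampler [7, 9]. Its rate of convergence has been studied since it was introduced. For tables of fixed dimensions, Diaconis and Saloff-Coste showed that the number of steps needed is of the order of the squared diameter; see [9]. Polynomial bounds were proved for two rows in [15], and for a heat-bath version with a bounded number of rows in [6]. Related walks handle margins that exceed a large power of $n$ [5, 11, 20]. For margins like ours, a quasi-polynomial counting algorithm is given in [3]. Cutoff is known for the analogue with entries in $\mathbb Z/q\mathbb Z$ [21], where no move is ever blocked. We know of no earlier result that finds even the order of the mixing time when both dimensions grow and the density stays positive.

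Our method is adapted from Graham's study of the mean-field zero-range process [12]. There, each box behaves like a biased random walk on $\mathbb N$, with a bias set by the fraction of empty boxes. Comparison with a fixed biased walk controls the tails. A log Sobolev inequality for the truncated walk then controls the entropy. Merle and Salez [19] built on [12] to prove cutoff for that process, and we use their picture of tall piles dissolving into a liquid; see also [14].

A cell of a table is also a biased random walk. If $u_i$, $v_j$ and $p$ are the occupied fractions of row $i$, of column $j$ and of the whole table, then cell $(i,j)$ steps up at rate about $u_iv_j$ and down at rate about $p$. Three things are different. The rate $p$ can be as small as $1/n$. The ratio $u_iv_j/p$ can exceed 1, so new piles can form. Finally, there are $2n-1$ conservation laws instead of one.

Section 3 contains the entropy inequalities that we need. In Section 4, we find how long it takes for $p$ to become of order one. In Section 5, we show that the mean field $(u,v)$ then approaches its equilibrium value, and in Section 6 we deduce a bound on the cells. Sections 7 and 8 prove a log Sobolev inequality for truncated tables. The theorems are proved in Section 9.

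**2. Notation.** The margins are $\tau$-tame and $n$ is large. Positive constants $c,C$ may depend on $\tau$, and on $p_0$ where $p(X_0)\ge p_0$ is assumed. We write $L$ for a quantity of the form $(\log n)^C$. All three may change from line to line. A *line* is a row or a column. Every line sum lies in $[cn,Cn]$.

Let $Z=n^2p$ be the number of occupied cells. Note that $u_i,v_j,p\ge1/n$. A cell $e=(i,j)$

(2.1) gains a ball at a rate in $[u_iv_j-2/n,\ u_iv_j]$ and, if occupied, loses one at a rate in $[p-2/n,\ p]$.

The loss rate is also at least $cp$. Indeed, the number of occupied cells outside row $i$ and column $j$ is at least $Z-2n$, and it is at least $cn$.

Let $u_i^*$, $v_j^*$ and $p^*$ be the averages of $\theta$ over row $i$, column $j$ and all cells. Then $u_i^*v_j^*=p^*\theta_{ij}$. Put
$$\Delta=\frac1n\sum_i|u_i-u_i^*|+\frac1n\sum_j|v_j-v_j^*|\ \ge\ |p-p^*|.$$

For a finite chain with rates $Q$ and reversible distribution $\pi$, write
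$$\mathcal E(g)=\frac12\sum_{T,T'}\pi(T)Q(T,T')(g(T')-g(T))^2,\qquad \operatorname{Ent}(f)=\pi\Big(f\log\frac f{\pi(f)}\Big).$$
The functional $\operatorname{Ent}$ is subadditive, and $\operatorname{Ent}(f)\le\pi(f)\log(1/\pi_{\min})$. For a probability measure $\mu=f\pi$, let $D(\mu)=\operatorname{Ent}(f)$ and $I(\mu)=\mathcal E(\sqrt f)$. If $\mu_t$ is the law of the chain at time $t$, then [8]
$$\frac d{dt}D(\mu_t)\le-4I(\mu_t).\tag{2.2}$$
For our walk, $D\le\log|\Omega|\le Cn^2$.

**3. Entropy and flux.** If little entropy is being produced, then every net flux is small. This is familiar from the theory of hydrodynamic limits [13].

LEMMA 3.1. *For a finite reversible chain, and $F$ with $F(T,T')=-F(T',T)$,*
$$\Big|\sum\mu(T)Q(T,T')F(T,T')\Big|^2\le2I(\mu)\sum\mu(T)Q(T,T')F(T,T')^2.$$

We also need a statement about single paths. It is a form of the fluctuation theorem [17]. Give each move a weight $\omega(T,T')\in[0,2\log n]$, fix $\delta\in(0,1)$, and set
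$$G_+(T)=\sum_{T'}Q(T,T')\,\omega(T,T'),\qquad G_-(T)=\sum_{T'}Q(T,T')\big(e^{\omega(T',T)}-1\big),$$
$$\Gamma=(1-\delta)G_+-G_-.$$

LEMMA 3.2. *Suppose $\Gamma\ge-n^2$ and $\sum_Te^{-\ell(T)}\le1$. From any table, with probability $1-\mathrm o(1)$,*
$$\int_0^t\Gamma(X_s)\,ds\le\ell(X_t)+2n\qquad\text{for all }t\le n^2.$$

Think of $\ell(T)$ as the length of a description of $T$. A walk that has produced a lot of entropy cannot be at a table with a short description.

LEMMA 3.3. *For each $\eta>0$, $\pi(\Delta>\eta)\le\exp(-c_\eta n^2)$.*

PROOF OF LEMMA 3.1. The flux equals $\frac12\sum\pi(T)Q(T,T')(f(T)-f(T'))F(T,T')$. Factorize $f(T)-f(T')$ as a difference of squares and apply the Cauchy–Schwarz inequality. □

PROOF OF LEMMA 3.2. Let $J_t$ be the total weight of the moves made by time $t$. As $Q$ is symmetric, a path and its reversal have the same likelihood given their starting points. Reversal turns $\exp(J_t-\int_0^tG_-)$ into the exponential martingale for the weights $(T,T')\mapsto\omega(T',T)$. Its expectation on the event $\{X_t=T\}$ is therefore at most 1, for every $T$. Hence
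$$\mathbb E\exp\Big(J_t-\int_0^tG_--\ell(X_t)\Big)\le1.$$
Let $\epsilon=\delta/\log n$, so that $1-e^{-\epsilon\omega}\ge\epsilon(1-\delta)\omega$. A second exponential martingale gives
$$\mathbb E\exp\Big(-\epsilon J_t+\epsilon(1-\delta)\int_0^tG_+\Big)\le1.$$
Combine the two bounds by Hölder's inequality, with weights $\epsilon/(1+\epsilon)$ and $1/(1+\epsilon)$. The term $J_t$ cancels, and we find that for each $t$,
$$\mathbb P\Big(\int_0^t\Gamma-\ell(X_t)\ge n\Big)\le e^{-\epsilon n/2}.$$
If the difference ever reaches $2n$, then with probability at least $1/2$ there is no move in the next $n^{-2}$ units of time, and it stays above $n$ throughout that period. Integrating the last display over $t\le n^2+1$ completes the proof. □

PROOF OF LEMMA 3.3. Give the cells independent geometric entries with ratios $\theta_{ij}$. Conditioned on $\Omega$, this matrix has law $\pi$. Without conditioning, Hoeffding's inequality and a union bound over the signs in $\Delta$ give $\mathbb P(\Delta>\eta)\le e^{-c_\eta n^2}$. It remains to show that $\mathbb P(\Omega)=e^{-\mathrm o(n^2)}$.

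With probability at least $1/2$, every line sum is within $n^{2/3}$ of its target. Remove balls until no line is too full, then add balls until the matrix is in $\Omega$. This takes $\mathrm O(n^{5/3})$ operations, each of which changes the probability of the matrix by a bounded factor. Each table arises from at most $\exp(\mathrm O(n^{5/3}\log n))$ matrices. □

**4. The sparse phase.** Suppose each row has nearly all of its balls in one pile. The $n$ piles each shed balls at rate $p=Z/n^2$, and those balls tend to land in empty cells. So $Z$ grows like $ne^{t/n}$. The first lemma shows that the growth is no faster than this, and the second shows that no table is much slower.

LEMMA 4.1. *If $X_0$ has $k$ occupied cells, then $\mathbb EZ(X_t)\le k\exp(kt/n^2)$.*

LEMMA 4.2. *For each $\delta>0$ there is $p_0>0$ such that from any table, with probability $1-\mathrm o(1)$, $p(X_t)>p_0$ for some $t\le(1+\delta)n\log n$.*

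Once it has left the sparse phase, the walk does not return.

LEMMA 4.3. *For each $p_0>0$ there is $p_1>0$ such that if $p(X_0)\ge p_0$, then $\mathbb P(p(X_t)\le p_1)\le e^{-n}$ for all $t\ge1$.*

PROOF OF LEMMA 4.1. Let $Y$ be $k$ plus the number of balls outside the initial support. Then $Z\le Y$, and by (2.1) the drift of $Y$ is at most $kp\le kY/n^2$. □

PROOF OF LEMMA 4.2. Take $\delta$ small. In this proof $c$ and $C$ do not depend on $\delta$, and we obtain the time $(1+C\delta)n\log n$.

*The weights.* Let $\bar r$ be the largest line sum, let $\kappa=\lceil5\log_2n\rceil$, and let $\Lambda\geq1$ be a constant chosen below. For $e=(i,j)$ define
$$h(k)=\max\Big\{\frac{(k-1)_+}{\bar r},\ \min\{1,2^{k-\kappa}\}\Big\},\qquad\lambda_e=\log_+\frac p{\Lambda u_iv_j},\qquad\omega_e=h(T_e)\lambda_e.$$
Let $W$ be the sum of $\omega_e$ over the occupied cells. Give a move from $T$ that takes balls from $e$ and $e'$ the weight $\max\{\omega_e,\omega_{e'}\}$, evaluated at $T$. Since occupied cells lose balls at rate at least $cp$,
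$$G_+\ge cpW.\tag{4.1}$$

Suppose a move $T\to T'$ adds a ball to $e=(i,j)$. The number of occupied cells in a line changes by at most one, and stays positive. Also $Z$ changes by at most two. Thus $\lambda_e(T')\le\lambda_e+\log\rho_e$, where
$$\rho_e=\Big(1+\frac2{nu_i}\Big)^2\Big(1+\frac2{nv_j}\Big)\le27.$$
By (2.1), and $e^{hy}-1\le h(e^y-1)$ for $h\in[0,1]$,
$$G_-\le\sum_eu_iv_j\,h(T_e+1)\big[\rho_e(e^{\lambda_e}-1)+(\rho_e-1)\big].$$
Now $\sum_eu_iv_j(\rho_e-1)\le Cnp$. Furthermore,
$$u_iv_j(e^{\lambda_e}-1)\le\frac p\Lambda\min\{\lambda_e,1\},\qquad h(k+1)\le2h(k)+\frac{1_{\{k\ge1\}}}{\bar r},\qquad h(0)\le n^{-5}.$$
Hence $G_-\le CpW/\Lambda+Cnp$. By (4.1) we can choose $\Lambda=\Lambda(\delta)$ so that
$$\Gamma\ge(1-2\delta)G_+-Cnp.$$

Call a cell *light* if $u_i,v_j\le p/\delta$. At most $2\delta n$ lines violate this bound, so the light cells hold all but $C\delta n^2$ balls. Each light cell has $\lambda_e\ge\log(1/p)-C_\delta$. The linear part of $h$ now gives $W\ge cn\log(1/p)$ for $p\le p_0$, provided $p_0=p_0(\delta)$ is small. Decreasing $p_0$ if necessary,
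$$\Gamma\ge(1-3\delta)G_+\ge cnp\log(1/p)\qquad\text{if }p\le p_0.\tag{4.2}$$

Call $p$ *intermediate* if $n^{-1}\log^2n\le p\le\exp(-\sqrt{\log n})$. In this range the cells with fewer than $\kappa$ balls hold $\mathrm o(n^2)$ balls in total. So all but $C\delta n$ rows contain a light cell with at least $\kappa$ balls. Select one in each such row. A selected cell can be paired in a move with at least $Z-3n$ unselected occupied cells. Therefore
$$G_+\ge(1-C\delta)\,n^{-1}Z\log(1/p)\qquad\text{if $p$ is intermediate}.\tag{4.3}$$

*The descriptions.* We use the shorter of two descriptions, at an extra cost of $\log2$. The first gives $Z$, the support, and the positive entries. There are at most $Cn^2$ balls, so binomial estimates give
$$\ell\le CZ\log(2/p).\tag{4.4}$$

The second begins with all the $u_i$ and $v_j$. These determine the set $\mathcal H=\{e:\lambda_e<1\}$. Since $\sum_eu_iv_j/p=Z$, we have $|\mathcal H|\le3\Lambda Z$. Divide the occupied cells into three classes, and record the class sizes $Z_1,Z_2,Z_3$. The cost so far is $Cn\log n$.

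(i) Cells in $\mathcal H$. Their positions cost $|\mathcal H|\log2$ and their entries cost $Z_1\log(Cn^2/Z_1)$.

(ii) Other cells with fewer than $\kappa$ balls. Their positions cost $Z_2\log(Cn^2/Z_2)$ and their entries cost $Z_2\log\kappa$.

(iii) The rest. Each has $\omega_e\ge1$, so $Z_3\le W$. Each costs $C\log n$.

As $Z_i\log(Z/Z_i)\le Z$, we obtain
$$\ell\le Z\log(1/p)+C_\delta Z\log\kappa+C(W+n)\log n.$$
For intermediate $p$, we have $\log\kappa=\mathrm o(\log(1/p))$ and $n\log n=\mathrm o(Z)$. Also $W\log n=\mathrm o(nG_+)$ by (4.1). Together with (4.2) and (4.3), this shows that
$$\ell+2n\le(1+C\delta)\,n\Gamma\qquad\text{if $p$ is intermediate}.\tag{4.5}$$

*The time.* Work on the event in Lemma 3.2. Stop at time $n^2$, or earlier if $p$ exceeds $p_0$. Let $\Phi(t)=\int_0^t\Gamma(X_s)\,ds$. By (4.2), $\Phi$ increases at rate at least 1, so $\Phi\ge n$ after time $n$. Whenever $p$ is intermediate, (4.4) gives $\Phi\le n^2$, and (4.5) gives
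$$(\log\Phi)'\ge\frac1{(1+C\delta)n}.$$
The time spent in the intermediate range is therefore at most $n+(1+C\delta)n\log n$.

Whenever $p\in(s/2,s]$ with $s\le p_0$, we have $\Phi'\ge cns\log(1/s)$ and $\Phi\le Cn^2s\log(1/s)$. So the time spent in any one such interval is at most $Cn$. The rest of $[1/n,p_0]$ is covered by $\mathrm O(\sqrt{\log n})$ of these intervals. □

PROOF OF LEMMA 4.3. Let $X_0=T$ and $s=p_0^2/50$. We claim that $\mathbb P(X_s=T')\le e^{-cn^2}$ for every $T'$. Except with probability $e^{-cn^2}$, there are at most $sn^2$ moves by time $s$. This proves the claim if $T$ and $T'$ differ in more than $4sn^2$ cells.

Otherwise, at least $(p_0-4s)n^2$ occupied cells of $T$ have the same entry in $T'$. Let $Y$ count those of them whose current entry is different. During the first $sn^2$ moves, (2.1) shows that the drift of $Y$ is at least
$$n^2\big[(p_0-8s)(p_0-5s)-8s\big]\ge p_0^2n^2/2.$$
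Its jumps are bounded and occur at rate at most $n^2$. By the exponential martingale inequality, $Y(s)>0$ except with probability $e^{-cn^2}$. This proves the claim.

The transition matrices are doubly stochastic, so the claim persists at all later times. By (4.4), at most $\exp(Cn^2p_1\log(2/p_1))$ tables have $p\le p_1$. Take $p_1$ small. □

**5. The mean field.** The dissipation $I$ controls the distance from the mean field to its equilibrium value. This plays the part that the entropy production formula for the fluid limit plays in [12].

LEMMA 5.1. *Suppose $p(X_0)\ge p_0$ and the entries of $X_0$ are at most $M$. For $t\ge1$,*
$$\mathbb E\Delta(X_t)^2\le\frac Cn\sqrt{(M+t)\,I(\mu_t)}+\frac C{\sqrt n}.$$

The quantity $\Delta$ is an average, and it says nothing about any particular line. However, when $\Delta$ is small, each line is close to a mean-field zero-range process with site-dependent rates. That process cannot keep too many sites occupied.

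LEMMA 5.2. *Let $R\ge1$ and $n\ge R^2$. From any table, and for every row $i$,*
$$\mathbb E\int_0^R(u_i-u_i^*)_+\,dt\le CR^{7/8}+2R\,\mathbb E\int_0^R\Delta\,dt.$$
*The same holds for columns.*

PROOF OF LEMMA 5.1. Set
$$\alpha_i=\frac{u_i}{u_i^*}\sqrt{\frac{p^*}p},\qquad\beta_j=\frac{v_j}{v_j^*}\sqrt{\frac{p^*}p},\qquad\phi(a)=\frac{a-1}{a+1},\qquad g_{ij}=\frac{\phi(\alpha_i)+\phi(\beta_j)}{1-\theta_{ij}}.$$
Each $g_e$ is bounded. As $p\ge1/n$, it changes by $\mathrm O(n^{-1/2})$ in one move. Apply Lemma 3.1 to
$$F(T,T')=\sum_e(T'_e-T_e)\max\{T_e,T'_e\}\,\frac{g_e(T)+g_e(T')}2.$$
By (2.1),
$$\sum_{T'}QF=\sum_{i,j}g_{ij}\big[(T_{ij}+1)u_iv_j-pT_{ij}\big]+\mathrm O(n^{3/2}).$$
The bracket can be written as
$$(T_{ij}+1)(u_iv_j-p\theta_{ij})-p(1-\theta_{ij})(T_{ij}-m_{ij}).$$
The second term contributes nothing to the sum, because $T$ and $m$ have the same margins. For the first term, note that
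$$u_iv_j-p\theta_{ij}=p\theta_{ij}(\alpha_i\beta_j-1),\qquad\phi(\alpha_i)+\phi(\beta_j)=\frac{2(\alpha_i\beta_j-1)}{(1+\alpha_i)(1+\beta_j)},$$
and that $(1+\alpha_i)(1+\beta_j)\le C/p$. Its contribution is therefore at least
$$c\sum_{i,j}(u_iv_j-p\theta_{ij})^2\ge cn^2p^2\Delta^2.$$
The last step is Jensen's inequality: the average of $u_iv_j-p\theta_{ij}$ over $j$ is $p(u_i-u_i^*)$, and similarly over $i$.

On the other side, $\sum_{T'}QF^2\le C\sum_e(T_e+1)^2$. This sum starts below $Cn^2M$ and has drift at most $Cn^2$. Lemma 3.1 now gives the stated bound for $\mathbb E[p^2\Delta^2]$. Lemma 4.3 removes the factor $p^2$. □

PROOF OF LEMMA 5.2. Within row $i$, a ball moves from an occupied site $j$ to a site $l\neq j$ at rate $\tilde v_l/n$, where $|\tilde v_l-v_l|\le1/n$. Let $Y$ be the process with the same initial row and with rates $v_l^*/n$ instead.

Couple the two by making the same attempts as often as possible. A common attempt does not increase the $\ell^1$ distance. The other attempts occur at total rate at most $n\Delta+1$, and each increases the distance by at most 2. So if $u$ is the occupied fraction of $Y$, then
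$$\mathbb E|u_i-u|\le2\,\mathbb E\int_0^R\Delta+2R/n\qquad\text{throughout }[0,R].$$
It is enough to prove that $\mathbb E\int_0^R(u-u_i^*)_+^2\le CR^{3/4}$.

The chain $Y$ is reversible with respect to weights $\prod_l(v_l^*)^{Y_l}$. Every state has stationary probability at least $e^{-Cn}$, so its dissipation satisfies $\int_0^RI\,dt\le Cn$ by (2.2). Let $k=\lceil R^{1/4}\rceil$. Use Lemma 3.1 with $F$ as in the previous proof, but with the maximum truncated at $k$ and with $g_l=(u-u_i^*)_+/(1-\theta_{il})$. Then $\sum QF^2\le Ck^2n$, and
$$\sum QF=\sum_lg_l\big[uv_l^*\,((Y_l+1)\wedge k)-p^*(Y_l\wedge k)\big]+\mathrm O(k).$$
If $u>u_i^*$, the bracket is at least
$$(u-u_i^*)v_l^*+p^*\big[(1-\theta_{il})(m_{il}-Y_l)-1_{\{Y_l\ge k\}}\big].$$
We have $\sum_l(m_{il}-Y_l)=0$, and at most $Cn/k$ sites have $Y_l\ge k$. Hence
$$\sum QF\ge cn(u-u_i^*)_+^2-Cn/k-Ck.$$
Integrating Lemma 3.1 over $[0,R]$ gives
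$$\mathbb E\int_0^R(u-u_i^*)_+^2\le C\big(R/k+kR/n+k\sqrt R\big)\le CR^{3/4}.\qquad\square$$

**6. Bounds on the cells.** At equilibrium, a cell has drift $u_i^*v_j^*-p^*=-p^*(1-\theta_{ij})$. Lemma 5.2 lets us compare every cell with a biased random walk that drifts toward zero, for as long as $\Delta$ stays small on average. For a truncation level $K$, we measure the tails by
$$\Psi(T)=\sum_e2^{T_e-K},\qquad\psi(\mu)=\mu(\min\{\Psi,1\}).$$

LEMMA 6.1. *There are $K=\lceil C\log n\rceil$ and $\eta>0$, with $C$ and $\eta$ depending only on $\tau$, such that the following hold. Suppose the entries of $X_0$ are almost surely at most $M$, where $M\geq1$.*

(i) *For $t\le n^2$, $\ \int_0^t\psi(\mu_s)\,ds\le CM+C\int_0^t\mathbb E\Delta(X_s)\,ds$.*

(ii) *If $\mathbb P(\Delta(X_s)>\eta)\le e^{-n}$ for all $s$, then $\psi(\mu_s)\le n^{-9}$ for $CM\le s\le n^2$.*

We keep this $K$ from now on. Let $\Omega_K$ be the set of tables with entries at most $K$. By Lemma 3.3, part (ii) applies to the stationary walk, so
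$$\pi(\Omega_K)\ge1-n^{-9}.\tag{6.1}$$

PROOF OF LEMMA 6.1. Choose $\gamma>0$, depending on $\tau$, with $p^*(1-\theta_{ij})\ge3\gamma$ for all cells. By (2.1), the drift of cell $e=(i,j)$ is at most
$$-3\gamma+(u_i-u_i^*)_++(v_j-v_j^*)_++\Delta+2/n+1_{\{T_e=0\}}.$$
Divide time into windows $[qR,(q+1)R)$. Let $H_q$ be the entry in $e$ at time $qR$, and let $\Delta_q$ be the integral of $\Delta$ over window $q$. Take $R$ to be a large constant, and then take $k_0$ so large that a cell with $k_0$ balls is unlikely to empty in time $R$. By Lemma 5.2, on the event $\{H_q\ge k_0\}$,
$$Y_q=H_{q+1}-H_q-5R\Delta_q+\gamma R$$
has conditional mean at most $-\gamma R$.

The variable $|Y_q|$ is dominated by a constant plus a Poisson$(2R)$ variable. So for a small constant $b>0$, the conditional mean of $e^{bY_q}$ is at most 1 on the same event. By Markov's inequality and a union bound, the following two statements hold for all cells up to time $n^2$, except with probability $n^{-10}$:

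(a) every sum of $Y_q1_{\{H_q\ge k_0\}}$ over consecutive windows is at most $C\log n$;

(b) no cell gains more than $C\log n$ balls in one window.

Call window $q$ *calm* if
$$5(\Delta_{q'}+\cdots+\Delta_{q-1})\le\gamma(q-q')/2\qquad\text{for all }q'<q.$$
Given a calm $q$, let $q'\le q$ be least such that $H_{q'},\dots,H_{q-1}\ge k_0$. By (a),
$$H_q\le H_{q'}+C\log n-\gamma R(q-q')/2.$$
If $q'=0$ then $H_{q'}\le M$. Otherwise $H_{q'}\le k_0+C\log n$ by (b). So in any calm window that starts after time $CM$, all entries stay below $C\log n$. Choose $K$ so that this forces $\Psi\le n^{-10}$.

We now count the windows that start by time $t$ and are not calm. Take the last of them, $q$, with a witness $q'$, and discard the windows in $(q',q]$. Repeat. The blocks $[q',q)$ are disjoint, so the number of windows discarded is at most $(10/\gamma)\int_0^t\Delta$. This proves (i).

For (ii), take $\eta=\gamma/(20R)$. By Markov's inequality, except with probability $e^{-n/2}$ we have $\Delta_q\le\gamma/10$ for all the windows. Then every window is calm. □

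**7. Weakly repulsive spins.** The next lemma is about general spin systems. It allows interactions that are strong in total, provided each is weak and together they are repulsive.

Let $V$ be a finite set with $|V|\ge3$. Consider a probability measure
$$\nu(A)\propto e^{-U(A)}\prod_{x\in V}w_x(A_x),\qquad A\in\{0,\dots,K\}^V,$$
where the weights $w_x$ are positive and $U$ is twice continuously differentiable on $[0,K]^V$. Write $\operatorname{Ent}_x$ for the entropy conditional on all the spins except $A_x$.

LEMMA 7.1. *Suppose there are positive semidefinite matrices $H(A)$, and numbers $\epsilon_{xy}=\epsilon_{yx}$, such that for $x\ne y$,*
$$K^2|\partial_x\partial_yU(A')-H_{xy}(A)|+K^4H_{xy}(A)^2\le\epsilon_{xy}$$
*whenever $A'\in[0,K]^V$ agrees with $A$ off $\{x,y\}$. Suppose also that*
$$K^2H_{xx}(A)+\sum_{y\ne x}\epsilon_{xy}\le\epsilon\qquad\text{for all }x,A.$$
*If $\epsilon\log|V|$ is below a small universal constant, then for all $f\geq0$,*
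$$\operatorname{Ent}_\nu(f)\le2\sum_x\nu(\operatorname{Ent}_xf).$$

We first find the spectral gap by a Bochner-type argument, as in [4]. Positive definiteness is used in a similar way in [16]. The passage from variance to entropy is the entropic independence method of [1].

PROOF OF LEMMA 7.1. Let $P_x$ be the conditional expectation given all spins except $A_x$. Put $S_x=1-P_x$ and $\gamma_x=P_x(A_x\,S_xf)$. We claim that for $x\ne y$,
$$\langle S_xf,S_yf\rangle\ge\nu(H_{xy}\gamma_x\gamma_y)-C\epsilon_{xy}\big(\|S_xf\|^2+\|S_yf\|^2\big).\tag{7.1}$$

To prove this, condition on the spins off $\{x,y\}$. Write $s,t$ for the centered spins at $x,y$, and put $e=\epsilon_{xy}$ and $\sigma^2=\|S_xf\|^2+\|S_yf\|^2$. Let $h$ be one of the values of $H_{xy}$. Then $K^2|h|\le\sqrt e$, and the other values are within $2e/K^2$ of $h$.

Let $\rho$ be the density of $(s,t)$ with respect to the product of its marginals. Up to a function of $s$ and a function of $t$, $\log\rho$ equals $-hst+\mathrm O(e)$. In particular $\rho=1+\mathrm O(\sqrt e)$, so $\log\rho=\rho-1+\mathrm O(e)$. Centering in both variables under the product measure leaves $\rho-1$ unchanged, and so
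$$\rho=1-hst+\mathrm O(e).$$

Up to a constant, write $f=f_1(s)+f_2(t)+f_{12}$. Here $f_1$ and $f_2$ are centered, and $f_{12}$ is orthogonal to all functions of $s$ and all functions of $t$. Then
$$S_xf=f_{12}+f_1-P_xf_1,\qquad |P_xf_1|\le C\sqrt e\,\|f_1\|,$$
and likewise for $y$. It follows that $f_1,f_2,f_{12}$ have norms at most $2\sigma$. With $c_1=\langle f_1,s\rangle$ and $c_2=\langle f_2,t\rangle$,
$$\langle S_xf,S_yf\rangle=\|f_{12}\|^2-\langle f_1,f_2\rangle+\langle P_xf_1,P_yf_2\rangle=\|f_{12}\|^2+hc_1c_2+\mathrm O(e\sigma^2).$$
Moreover, $\|\gamma_x-c_1\|$ and $\|\gamma_y-c_2\|$ are at most $CK(\sqrt e\,\sigma+\|f_{12}\|)$. Hence
$$|\nu(H_{xy}\gamma_x\gamma_y)-hc_1c_2|\le Ce\sigma^2+C\sqrt e\,\sigma\|f_{12}\|\le\|f_{12}\|^2+Ce\sigma^2.$$
Averaging over the conditioning gives (7.1).

Sum (7.1) over $x\ne y$. Since $H$ is positive semidefinite and $\nu(\gamma_x^2)\le K^2\|S_xf\|^2$,
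$$\Big\|\sum_xS_xf\Big\|^2\ge(1-C\epsilon)\sum_x\|S_xf\|^2.$$
So $\sum_xS_x$ has spectral gap at least $1/a$, where $a=1+C\epsilon$. In particular,
$$\operatorname{Var}_\nu\Big(\sum_xg_x(A_x)\Big)\le a\sum_x\nu(g_x^2)\tag{7.2}$$
for all functions $g_x$. This holds whatever the weights $w_x$ are.

For positive functions $z_x$, let $\Phi(z)=\log\nu(\prod_xz_x(A_x)^{1/a})$. Its second derivative in the direction $(z_xg_x)$ is $a^{-2}\operatorname{Var}(\sum g_x)-a^{-1}\sum\mathbb Eg_x^2$, computed under a reweighted measure. By (7.2), $\Phi$ is concave. Comparing it with its tangent at $z=1$ shows that $\Phi(z)\le0$ if each $\nu(z_x)=1$. Take $z_x$ to be the marginal densities of a positive density $f$. The variational formula for entropy gives
$$\sum_x\operatorname{Ent}_\nu\big(\nu(f\mid A_x)\big)\le a\operatorname{Ent}_\nu(f).$$

The hypotheses survive conditioning on any set of spins. Let $E_k$ be the expected entropy of $f$ conditional on the spins outside a uniformly random set of $k$ sites. The chain rule gives $E_k\le E_{k-1}+(a/k)E_k$. Therefore
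$$\sum_x\nu(\operatorname{Ent}_xf)=|V|E_1\ge\operatorname{Ent}_\nu(f)\prod_{k=2}^{|V|}\Big(1-\frac{a-1}{k-1}\Big)\ge\frac12\operatorname{Ent}_\nu(f).\qquad\square$$

**8. Truncating the table.** We now prove a log Sobolev inequality for functions that live on $\Omega_K$.

LEMMA 8.1. *If $g$ vanishes outside $\Omega_K$, then $\operatorname{Ent}(g^2)\le L\,\mathcal E(g)+Cn^{-9}\pi(g^2)$.*

The law of the walk is not supported on $\Omega_K$. As in Lemma 7.1 of [12], we can adapt the inequality at the price of a tail term.

LEMMA 8.2. *For every probability measure $\mu$ on $\Omega$,*
$$D(\mu)\le L\,I(\mu)+Cn^2\psi(\mu)+Cn^{-9}.$$

To deal with the conservation laws, we use the classical fact that a geometric variable has a Poisson component. The Poisson part of a table is a uniform matching. It absorbs the constraints, and leaves the rest of the table with only a weak repulsion.

We will use two known inequalities. For a uniform permutation $\sigma$ of $N\geq2$ objects [8, 18],
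$$\operatorname{Ent}(\varphi^2)\le\frac{C\log N}N\sum_{k<l}\mathbb E\big(\varphi(\sigma\circ(k\,l))-\varphi(\sigma)\big)^2.\tag{8.1}$$
For any positive probability measure $\nu$ on a finite set, Corollary A.4 of [8] gives
$$\operatorname{Ent}_\nu(\varphi^2)\le\big(2+\log(1/\nu_{\min})\big)\operatorname{Var}_\nu(\varphi).\tag{8.2}$$

PROOF OF LEMMA 8.1. *Splitting the table.* Let
$$\beta_k=\sum_{l=0}^k\frac{(-1/2)^l}{l!}\in[1/2,1].$$
The generating function of $(\beta_k)$ is $e^{-z/2}/(1-z)$, so $\sum_{b=0}^k\beta_{k-b}2^{-b}/b!=1$. Given $T\sim\pi$, choose the entries of $B$ independently, with
$$\mathbb P(B_e=b\mid T)=\beta_{T_e-b}\,2^{-b}/b!,$$
and set $A=T-B$. The line sums $a_i,b_j$ of $B$ and its total $N$ are affine functions of $A$.

Given $A$, the law of $B$ is proportional to $1/\prod_eB_e!$. In other words, give row $i$ a set of $a_i$ stubs and column $j$ a set of $b_j$ stubs, match row stubs to column stubs uniformly, and count the pairs in each cell. The law of $A$ is
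$$\nu(A)\propto\frac{N!}{\prod_ia_i!\prod_jb_j!}\prod_e\beta_{A_e}2^{A_e}.\tag{8.3}$$
With $h(A)^2=\mathbb E[g^2\mid A]$ and $h\geq0$,
$$\operatorname{Ent}(g^2)=\mathbb E\operatorname{Ent}(g^2\mid A)+\operatorname{Ent}_\nu(h^2).$$

Let $a_0$ be the smallest line sum of $T$ divided by $10K$. If $T\in\Omega_{K+1}$, every line has at least $8a_0$ occupied cells, and each of them has $B_e\ge1$ with probability at least $1/4$. By Chernoff's bound,
$$\mathbb P\big(\text{some $a_i$ or $b_j$ is less than }a_0+1\mid T\big)\le\exp(-n^{2/3}),\qquad T\in\Omega_{K+1}.\tag{8.4}$$

*The matching.* A transposition of the matching either leaves $T$ unchanged or performs a move of the walk. The move that takes balls from $e$ and $e'$ arises from $B_eB_{e'}$ transpositions. It can change $g$ only if $T\in\Omega_{K+1}$. In that case $B_eB_{e'}\le(K+1)^2$, and (8.4) gives $\mathbb E[B_eB_{e'}/\max\{N,1\}\mid T]\le Ln^{-2}$. So (8.1) implies
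$$\mathbb E\operatorname{Ent}(g^2\mid A)\le L\,\mathcal E(g).$$

*Changing $A$.* Let $\mathcal G$ be the set of $A$ with entries at most $K$ and with all $a_i,b_j\ge a_0$. Take $A\in\mathcal G$, and write $A+ij$ for $A$ with one ball added at $(i,j)$.

Choose uniformly a stub of row $i$ and a stub of column $j$, and delete them. If they were not matched to each other, match their former partners. The result is a uniform matching for $A+ij$. The table $T$ is either unchanged, or makes the move that takes balls from $(i,l)$ and $(k,j)$. Given $B$, that move has probability $B_{il}B_{kj}/(a_ib_j)$. As before, this is at most $Ln^{-2}$ whenever the move changes $g$. By the triangle inequality in $L^2$ under this coupling,
$$\sum_{i,j}\sum_{A\in\mathcal G}\nu(A)\big(h(A+ij)-h(A)\big)^2\le L\,\mathcal E(g).\tag{8.5}$$

*Extending $\nu$.* Choose a smooth, convex, nondecreasing function $\chi\ge a_0/4$, with $\chi(a)=a$ for $a\ge a_0/2$ and $|\chi^{(k)}|\le Ca_0^{1-k}$ for $k=1,2,3$. For real $A\in[0,K]^{n\times n}$, put $\tilde a_i=\chi(a_i)$, $\tilde b_j=\chi(b_j)$ and $\tilde N=\sum_i\tilde a_i$. With factorials interpreted through the gamma function, define
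$$U=\sum_i\log\tilde a_i!+\sum_j\log\tilde b_j!-\log\tilde N!+2\log n\sum_i(\tilde a_i-a_i).$$
Let $\tilde\nu\propto e^{-U}\prod_e\beta_{A_e}2^{A_e}$ on $\{0,\dots,K\}^{n\times n}$. By (8.3), there is a constant $\zeta$ such that $\tilde\nu=\zeta\nu$ on the part of this set where all $a_i,b_j\ge a_0/2$. Clearly $\zeta\le1/\nu(\mathcal G)$.

The main part of $U$ is
$$U_0=\sum_i\tilde a_i\big(\log(\tilde a_i/\tilde N)+2\log n\big)+\sum_j\tilde b_j(\log\tilde b_j-1).$$
This is convex in $(\tilde a,\tilde b)$ by the log-sum inequality. It is increasing in each of these variables, since $\tilde a_i/\tilde N\ge n^{-2}$ and $\tilde b_j\ge1$. As $\chi$ is convex, $U_0$ is convex in $A$. Let $H$ be its Hessian. For $x=(i,j)$ and $y=(k,l)$,
$$\begin{aligned}H_{xy}={}&1_{\{i=k\}}\Big[\frac{\chi'(a_i)^2}{\tilde a_i}+\chi''(a_i)\log\frac{n^2\tilde a_i}{\tilde N}\Big]\\&+1_{\{j=l\}}\Big[\frac{\chi'(b_j)^2}{\tilde b_j}+\chi''(b_j)\log\tilde b_j\Big]-\frac{\chi'(a_i)\chi'(a_k)}{\tilde N}.\end{aligned}$$

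All $\tilde a_i,\tilde b_j$ are at least $n/L$. So $|H_{xy}|$ is at most $L/n$ if $x$ and $y$ share a line, and at most $L/n^2$ otherwise. Varying $A_x$ and $A_y$ changes it by at most $L/n^2$ and $L/n^3$, respectively. The Stirling remainder $\log z!-z\log z+z$ has first and second derivatives $\mathrm O(1/z)$ and $\mathrm O(1/z^2)$. Hence these last two bounds also hold for $\partial_x\partial_y(U-U_0)$. Lemma 7.1 therefore applies to $\tilde\nu$, with $\epsilon=L/n$.

*One cell.* Let $\tilde h=h1_{\mathcal G}$. Fix all the entries of $A$ except $A_{ij}$, and suppose that some value of $A_{ij}$ puts $A$ in $\mathcal G$. Then $\tilde\nu=\zeta\nu$ for all $K+1$ values. By (8.3), the conditional law $\nu'$ of $A_{ij}$ is within a constant factor of a truncated geometric law, with ratio in $[1/L,L]$.

A geometric sequence is monotone, so $\nu'([0,k])\,\nu'((k,K])\le CK\nu'(k)$. Summing along the paths between pairs of points gives
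$$\operatorname{Var}_{\nu'}(\varphi)\le CK^2\sum_{k<K}\nu'(k)\big(\varphi(k+1)-\varphi(k)\big)^2.$$
By (8.2), the same bound holds for $\operatorname{Ent}_{\nu'}(\varphi^2)$, with $L$ in place of $CK^2$. Combining this with Lemma 7.1,
$$\begin{aligned}\operatorname{Ent}_\nu(\tilde h^2)&=\zeta^{-1}\operatorname{Ent}_{\tilde\nu}(\tilde h^2)+\nu(\tilde h^2)\log\zeta\\&\le L\sum_{i,j}\sum_{A\in\mathcal G,\,A_{ij}<K}\nu(A)\big(\tilde h(A+ij)-\tilde h(A)\big)^2+\pi(g^2)\log\frac1{\nu(\mathcal G)}.\end{aligned}$$

The terms with $A+ij\in\mathcal G$ are bounded by (8.5). In each remaining term, some $a_i$ or $b_j$ is less than $a_0+1$. By (8.4), those terms total at most $n^2\exp(-n^{2/3})\pi(g^2)$. Next, (6.1) and (8.4) give $\log(1/\nu(\mathcal G))\le Cn^{-9}$. Finally $\log(1/\nu_{\min})\le n^3$, so by (8.4),
$$\operatorname{Ent}_\nu(h^2-\tilde h^2)\le n^3\exp(-n^{2/3})\pi(g^2).$$
The result follows by subadditivity. □

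PROOF OF LEMMA 8.2. Let $\mu=f\pi$ and $\xi=(1-\Psi)_+$. Then $\xi$ vanishes outside $\Omega_K$. A move can at most halve $\Psi$, so no move from $T$ changes $\xi$ if $\Psi(T)\ge2$. Each cell changes at rate at most 2. Hence
$$\sum_{T'}Q(T,T')\big(\xi(T')-\xi(T)\big)^2\le4\min\{\Psi(T),1\},$$
and so $\mathcal E(\xi\sqrt f)\le2I(\mu)+4\psi(\mu)$. Apply Lemma 8.1 to $\xi\sqrt f$, and add the bound $\operatorname{Ent}(f(1-\xi^2))\le2\psi(\mu)\log|\Omega|$. □

**9. Convergence to equilibrium.** We use Lemma 8.2 twice. At first we only control the tails on average over time, which is enough to make $D=\mathrm o(n^2)$. That keeps the mean field near equilibrium at all later times. The tails then become negligible, and $D$ decays exponentially.

PROOF OF THEOREM 1.2. Take $L$ from Lemma 8.2, and let $t_0=M+L\log^2n$. Suppose $t/t_0\to\infty$. As $d_T$ is nonincreasing, we may assume that $t\le n^{3/2}$. As $t$ is otherwise arbitrary, it is enough to show that $d_T(Ct)\to0$. Cells gain balls at rate at most 1. So at any fixed time $s\ge t_0$, all entries are at most $3s$ with probability $1-\mathrm o(1)$.

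Choose integers $J\to\infty$ with $J^Jt_0\le t$. By (2.2), one of the $J$ intervals $[J^{k-1}t_0,J^kt_0]$, say $[t_1,t_2]$, satisfies
$$\int_{t_1}^{t_2}I(\mu_s)\,ds\le Cn^2/J.$$
By Lemma 5.1 and Jensen's inequality, the average of $\mathbb E\Delta(X_s)$ over this interval tends to zero. Apply Lemma 6.1(i) from time $t_1$, with $3t_1=\mathrm o(t_2)$ in place of $M$. It shows that the average of $\psi(\mu_s)$ also tends to zero. Averaging Lemma 8.2 over the interval, and recalling that $D$ is nonincreasing, we obtain
$$D(\mu_t)\le\frac{CLn^2}{Jt_2}+\mathrm o(n^2)=\mathrm o(n^2).$$

Write $\mu_t=f\pi$. Since $\mu_t(\log_+f)\le D(\mu_t)+1$, Markov's inequality shows that $\mu_t$ is within $\mathrm o(1)$ in total variation of a measure $\mu'$ with density at most $e^{\mathrm o(n^2)}$ and entries at most $3t$. Restart the walk from $\mu'$.

The bound on the density holds at all later times. By Lemma 3.3, the hypothesis of Lemma 6.1(ii) is satisfied. So for $Ct\le s\le n^2$, Lemma 8.2 and (2.2) give
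$$\frac d{ds}D(\mu'_s)\le-\frac4L\big(D(\mu'_s)-Cn^{-7}\big).$$
After a further time $L\log n\le t$, we have $D(\mu'_s)\le Cn^{-2}$. Pinsker's inequality completes the proof. □

PROOF OF THEOREM 1.1. Fix $\delta>0$. By Lemma 4.2, with probability $1-\mathrm o(1)$ the walk reaches a table with $p>p_0$ by time $(1+\delta)n\log n$. That table has entries at most $Cn$. By the strong Markov property and Theorem 1.2, a further time $n\sqrt{\log n}$ is enough for mixing. This proves the upper bound.

There is always a table with $k\le2n-1$ occupied cells: fill the cells greedily, completing a row or a column with each one. If $r_i=r_i'$ for all $i$, the diagonal table has $k=n$. Start from such a table, and let $t=(1-\delta)(n^2/k)\log n$. By Lemma 4.1, $\mathbb Ep(X_t)\le2n^{-\delta}$. By Lemma 3.3, $\pi(p\ge p^*/2)\to1$. Hence $d_T(t)\to1$. □

**10. The initial table and other margins.** The dependence on $M$ in Theorem 1.2 has the right order. A cell loses balls at rate at most 1. So by (6.1), if $M/\log n\to\infty$ then $d_T(M/2)\to1$.

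At the other extreme, the matrix $m$ can be rounded to a table with the same margins and bounded entries. From that table, Theorem 1.2 shows that $n^2(\log n)^{\mathrm O(1)}$ steps give an almost uniform sample. This is within a polylogarithmic factor of the number of cells. The choice of initial table thus changes the running time by a factor of nearly $n$.

We have not proved cutoff for all tame margins. When the row and column sums differ, the growth rate in the sparse phase should depend on the smallest number of cells that can carry most of the balls, which lies between about $n$ and $2n$. Nor have we found the cutoff window, which we expect to be of order $n$. For margins that are not tame, some cells can hold many balls at equilibrium [2, 10], and the comparison in Section 6 no longer applies.
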